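\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Free complements of polynomials]{Polynomials in free semicircular variables, and their free complements}
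\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the von Neumann algebra generated by a self-adjoint polynomial in $n\geq2$ free semicircular variables. We show that it has a free complement whenever the polynomial is not composite, and that an automorphism then maps it onto the algebra of a single generator. This settles Popa's free complementation problem for all maximal abelian subalgebras generated by such polynomials. The proof combines a two-point equation for matrix subordination functions with trace-preserving flows.
\end{abstract}
\maketitle

\section{Introduction}

A subalgebra $A$ of a tracial von Neumann algebra $M$ is \emph{freely complemented} if $M=A*N$ for some subalgebra $N$. The freeness properties used to characterize distributions give explicit examples. If $X,Y$ are free and have suitable free-Kummer and free Poisson laws, then
$$U=(1+X)^{-1/2}Y(1+X)^{-1/2},\qquad V=(1+U)^{1/2}X(1+U)^{1/2}$$
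are free \cite{Pi,Sw}, and they generate $W^*(X,Y)$. Thus $W^*(U)$ is freely complemented. This particular formula works only for special laws. One may ask which variables have a free complement when no formula is prescribed.

Popa \cite{Po83} proved that a diffuse, abelian, freely complemented subalgebra is maximal amenable, and in particular maximal abelian (a masa). He asked which maximal amenable subalgebras of the free group factor $L(\F_n)$ are freely complemented; see \cite[Section 5]{Po21} and the discussion in \cite{BDH}. Jekel's triangular transport for convex potentials \cite{Je} gives a complement for small perturbations of a semicircular generator. Boschert, Davis and Hiatt \cite{BDH} treated masas assembled from corners of free generators. Shlyakhtenko \cite{Sh1} found a complement for the group commutator in $L(\F_2)$. The isomorphism $L(\F_n)\cong L(\F_{n+1})$ was then proved by OpenAI \cite{OA}, and a $C^*$-algebraic version with semicircular generators was given in \cite{Sh2}. None of these results covers a general polynomial.

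Let $s_1,\dots,s_n$, $n\geq2$, be free standard semicircular variables and put $M=W^*(s_1,\dots,s_n)\cong L(\F_n)$. A nonconstant $P\in\C\langle x_1,\dots,x_n\rangle$ is \emph{composite} if $P=f(h)$ for a polynomial $h$ and a polynomial $f$ in one variable with $\deg f\geq2$. We prove the following theorem.

\begin{theorem}\label{main}
Let $P=P^*$ be nonconstant and not composite, and let $A=W^*(P(s_1,\dots,s_n))$. Then $M=A*N$ with $N\cong L(\F_\infty)$. Moreover, some automorphism of $M$ maps $A$ onto $W^*(s_1)$.
\end{theorem}

No smallness or convexity is assumed. The theorem applies, for instance, to every self-adjoint polynomial of prime degree whose leading part is not a multiple of a power of a linear form. Composite polynomials reduce to this case.

\begin{corollary}\label{cor}
For every nonconstant $P=P^*$, the algebra $W^*(P(s_1,\dots,s_n))$ is contained in a masa of $M$ that is conjugate to $W^*(s_1)$ by an automorphism. It is freely complemented if and only if it is a masa.
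\end{corollary}

One step of our proof parallels a computation of \'Swieca \cite[Theorem 4.1]{Sw}. He evaluates an expectation with two resolvents and inserted elements. The two sides are summed separately into subordination functions, and their coupling is found from a closed linear equation. For the linearization $L(\zeta)$ of $P$ in Section \ref{sec:lin}, the corresponding formula for large $\zeta,\zeta'$ is
\begin{equation}\label{two}
(\id\otimes\tau)\big(L(\zeta')^{-1}XL(\zeta)^{-1}\big)=G(\zeta')\widetilde XG(\zeta),\qquad
\widetilde X-\eta\big(G(\zeta')\widetilde XG(\zeta)\big)=X.
\end{equation}
The linear operator in the second equation is known in random matrix theory as the stability operator \cite{EKN}. We use it on the real axis, where we show that it is invertible at distinct regular points. This gives our main technical result, Theorem \ref{gap}: away from finitely many spectral values and modulo commutators, the derivative of $P$ has a bounded right inverse. A second formula with two spectral parameters, Proposition \ref{kernel}, then lets us correct a flow so that it fixes $A$ away from those values.

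Several ideas are borrowed. The splitting in Lemma \ref{split} resembles the boundary realizations of Kuhn and Steger \cite{KS}. The flows extend those of Voiculescu \cite{Vo}. Section \ref{sec:abs} adapts the argument of \cite{OA}, with its long word, approximate inverse and Nielsen move, to flows that must fix a given algebra. The complete metric space used there follows \cite{Sh1}. We prove the versions we need. We do not treat polynomials in Haar unitaries or Popa's problem for arbitrary subalgebras.

Section 2 fixes notation and constructs the flows. Section 3 describes the linearization, and Section 4 contains the technical results. Theorem \ref{main} is proved in Section 5. Two auxiliary lemmas are proved in the Appendix.

\section{Background and notation}

All homomorphisms preserve the trace $\tau$. Let $z_0,z_1,\dots$ be free standard semicircular variables, free from $M$, and put $R=W^*(z_0,z_1,\dots)\cong L(\F_\infty)$. We write $\cP$ for the polynomials in $s_1,\dots,s_n$ and identify it with the free algebra.

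\subsection{Fock space and derivations}
The Wick words $W(\omega)$ form an orthonormal basis of $L^2(M)$. In this basis $s_j=\ell_j+\ell_j^*$, where $\ell_j$ prefixes the letter $j$, so $\ell_i^*\ell_j=\delta_{ij}$. The free difference quotients are
$$\partial_jW(\omega)=\sum_{\omega=\omega'j\omega''}W(\omega')\otimes W(\omega'').$$
Words in one letter are the Chebyshev polynomials $U_k$. Let $\cN$ be the length operator and let $\cN_1$ count the letter $1$. On tensors both count the two legs together. A vector is \emph{smooth} if it lies in the domain of every power of $\cN$. Smooth vectors of $L^2(M)$ are bounded operators, since $\|y\|\leq(k+1)\|y\|_2$ for $y$ homogeneous of degree $k$ \cite{BS}. The same notation is used when variables $z_j$ are adjoined.

Let $\fM=M\bar\otimes M^{op}$, with $(a\otimes b)(c\otimes d)=ac\otimes db$ and $(a\otimes b)\#y=ayb$. Let $\cS$ consist of those $\xi\in\fM$ for which $t\mapsto e^{it\cN}\xi e^{-it\cN}$ is norm $C^\infty$ on $L^2(\fM)$. This $*$-algebra contains the polynomial tensors, and its elements are smooth vectors. It is closed under inversion in $\fM$ and, by the Fourier transform, under smooth functional calculus of commuting self-adjoint elements. If $\varphi$ is a centered polynomial in one $z_j$, then $\|\xi\#\varphi\|_2=\|\xi\|_2\|\varphi\|_2$, and $\xi\#\varphi$ is smooth for $\xi\in\cS$.

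A \emph{smooth derivation} is a map $d(F)=\sum_j\partial_jF\cdot\xi_j$ on $\cP$ with $\xi_j\in\cS$. Examples are $\partial_j$ and $\iota(F)=F\otimes1-1\otimes F$. For $\xi\in\cS$ we write $d\xi$ for the derivation $F\mapsto d(F)\xi$. The \emph{divergence} $\Theta_d$ is defined by $(\tau\otimes\tau)(dF)=\tau(F\Theta_d)$. In the Wick basis,
\begin{equation}\label{conc}
\xi_j=\sum\xi_j(\omega,\omega')W(\omega)\otimes W(\omega')\quad\Longrightarrow\quad
\Theta_d=\sum\xi_j(\omega,\omega')W(\omega'j\omega).
\end{equation}
Counting the positions of the middle letter shows that $\Theta_d$ is smooth. It also gives
\begin{equation}\label{crude}
\|\Theta_{\partial_1\xi}\|_2\leq\|(\cN_1+1)^{1/2}\xi\|_2 .
\end{equation}
Clearly $\tau(\Theta_d)=0$ and $\Theta_{\partial_j}=s_j$. Applying the Leibniz rule to $\alpha F\beta$ gives
\begin{equation}\label{prod}
\Theta_{d(\alpha\otimes\beta)}=\beta\Theta_d\alpha-\beta(\tau\otimes\id)(d\alpha)-(\id\otimes\tau)(d\beta)\alpha .
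\end{equation}
By $C^1$ approximation, $\alpha$ and $\beta$ may also be smooth functions of self-adjoint polynomials.

\subsection{Trace-preserving flows}
Let $Q$ be generated by $M$ and finitely many $z_j$, and let $z$ be one of them. Given a smooth derivation $d$ and a polynomial $\varphi=\sum_{k\geq1}\varphi_kU_k(z)$, define a derivation on the polynomials of $Q$ by
$$D_{d,\varphi}(s_j)=d(s_j)\#\varphi,\qquad D_{d,\varphi}(z)=-\sum_{k\geq1}\varphi_kU_{k-1}(z)\Theta_d,$$
and by zero on the other generators. Call \emph{admissible} any finite sum of such derivations and of inner derivations $[\,\cdot\,,k]$ with $k$ smooth. The \emph{real part} of $D$ is $F\mapsto\frac12(DF+(DF^*)^*)$.

\begin{proposition}\label{flow}
The real part $D$ of an admissible derivation is essentially skew-adjoint on the polynomials. The unitaries $\beta_t=e^{t\overline D}$ restrict to automorphisms of $Q$.
\end{proposition}

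\begin{proof}
We first check that $\tau\circ D_{d,\varphi}=0$. By continuity we may assume that $d$ has polynomial values. Let $m,m_i$ denote centered polynomials in the generators other than $z$, and $b,b_i$ centered polynomials in $z$. The functional vanishes on commutators. It vanishes on $m$ and on $b$ because $\varphi$ and $\Theta_d$ are centered. So it suffices to test it on $m_1b_1\cdots m_kb_k$.

For $k\geq2$, differentiating $m_1$ gives terms $\tau(b_k\alpha\varphi\beta b_1\cdot m_2b_2\cdots m_k)$, where $\alpha,\beta$ do not involve $z$. Split $\alpha$ and $\beta$ into scalar and centered parts. No reduced word in the expansion of $b_k\alpha\varphi\beta b_1$ both begins and ends with an $m$-letter, so these terms vanish. The other factors are treated in the same way. For $k=1$ and $b_1=U_l(z)$, the two contributions are $\varphi_l\tau(m_1\Theta_d)$ and its negative.

Hence $\tau\circ D=0$ and $D$ is skew-symmetric. Let $\Pi_k$ project onto degree $k$. We have $DW(\omega)=\sum W(\omega')D(a)W(\omega'')$, summed over $\omega=\omega'a\omega''$. Consider the part of $D(a)$ of degree $t$. By the Wick product formula, $c$ of its letters are contracted to the left and $c'$ to the right. Contractions between $\omega'$ and $\omega''$ occur only when $c+c'=t$, and these terms lower the degree. For a fixed position and fixed $c,c'$, the remaining operator is a matrix of Hilbert--Schmidt norm $\|\Pi_tD(a)\|_2$, tensored with identities. Thus
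$$\|\Pi_lD\Pi_k\|\leq Ck\sum_{t>l-k}(t+1)\max_a\|\Pi_tD(a)\|_2\qquad(l\geq k).$$
By skew-symmetry, $\|\Pi_lD\Pi_k\|\leq C_r\min(k,l)(1+|k-l|)^{-r}$ for all $k,l,r$. Therefore
$$\|Dy\|_2\leq C\|\cN y\|_2,\qquad|\operatorname{Re}\langle Dy,\cN y\rangle|\leq C\langle\cN y,y\rangle .$$
Nelson's commutator theorem \cite[Theorem X.37]{RS} gives essential skew-adjointness.

Truncating the tensors $d(s_j)$ and the vectors $k$ gives trace-preserving polynomial $*$-derivations that converge to $D$ on polynomials. Each of them exponentiates to a group of automorphisms \cite[Theorem 3.8]{Vo}. These groups converge strongly on $L^2(Q)$ to $e^{t\overline D}$ \cite[Theorems VIII.21 and VIII.25]{RS}. A unitary strong limit of automorphisms is an automorphism.
\end{proof}

We write $D$ also for the closure. It satisfies the Leibniz rule on the bounded elements of its domain. For such an element $y=y^*$ and $g\in C^1(\R)$ we have $Dg(y)=g^{[1]}\#Dy$. Here the divided difference $g^{[1]}$ is applied to left and right multiplication by $y$.

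\subsection{Three quoted results}
\begin{fact}[\cite{Vol}]\label{bert}
If $P$ is not composite, then $P-\lambda$ is irreducible in $\cP$ for all but finitely many $\lambda\in\C$.
\end{fact}

\begin{fact}[{\cite[Section 3.2]{Co}}]\label{cohn}
Let $f\in\cP$ be irreducible, and let a square matrix be equivalent to $f\oplus1$ by invertible matrices over $\cP$. In every factorization of it into two square matrices, one factor is invertible.
\end{fact}

\begin{fact}[\cite{SS}]\label{alg}
A nonconstant $H=H^*\in\cP$ has no atoms. For $v,v'\in\cP$, the function $\tau(v(\zeta-H)^{-1}v')$ is algebraic.
\end{fact}

The second assertion is a case of the result of \cite[Section 5]{SS} that the trace maps rational power series over $\cP$ to algebraic ones.

\section{The linearization and its properties}\label{sec:lin}

Fix $P$ as in Theorem \ref{main}. After relabeling, $P$ involves $x_1$. Put $H=P(s_1,\dots,s_n)$ and let $\mu$ be its law.

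\subsection{A minimal pencil}
We construct a minimal self-adjoint linearization; compare \cite{EKN}. For a word $w$, let $w^{-1}P$ be obtained from the monomials of $P$ that begin with $w$ by deleting this prefix. Choose a basis $v_1=1,v_2,\dots,v_N$ of the span of $1$ and all $w^{-1}P$ with $w\neq\emptyset$, such that $v_2,\dots,v_N$ have no constant term. All $v_a$ have degree less than $\deg P$. Let $\bv$ be the column with entries $v_a$.

Write $P=\sum P_ww$ and $\Delta=\sum_{w,w'\neq\emptyset}P_{ww'}w\otimes w'$. Since $P=P^*$, there are Hermitian matrices $a_0,\dots,a_n$ such that
\begin{equation}\label{dP}
\partial_iP=\sum_{a,b}(a_i)_{ab}v_a^*\otimes v_b,\qquad\Delta-P(0)1\otimes1=\sum_{a,b}(a_0)_{ab}v_a^*\otimes v_b .
\end{equation}
Note that $a_1\neq0$. Put $a_0(\zeta)=a_0+\zeta e_{11}$ and $L(\zeta)=a_0(\zeta)-\sum_ia_ix_i$. Multiply the second leg of $\partial_iP$ on the left by $x_i$ and sum over $i$. The result is $\Delta+1\otimes(P-P(0))$, and hence
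\begin{equation}\label{null}
L(\zeta)\bv=(\zeta-P)e_1 .
\end{equation}

Let a prime denote deletion of the first row and column. The second legs of $\Delta$ span $\operatorname{span}(v_2,\dots,v_N)$, so $a_0'$ is invertible. By \eqref{null}, $a_0'^{-1}a_i'$ represents the map $v\mapsto x_i^{-1}v$ modulo constants. These maps lower the degree, so they are jointly nilpotent. Thus $L'$ is invertible over $\cP$, and its Schur complement is $\zeta-P$. In particular $L(\zeta)$ is equivalent to $(\zeta-P)\oplus1$.

\begin{lemma}\label{stable}
There is a finite set $\Sigma_0\subset\C$ such that the following hold for $\lambda\notin\Sigma_0$.
\begin{enumerate}
\item If all coefficients of $L(\lambda)$ map a subspace $\mathcal X\subset\C^N$ into one subspace of the same dimension, then $\mathcal X=0$ or $\mathcal X=\C^N$.
\item If $L(\lambda')=C_1L(\lambda)C_2$ with invertible scalar matrices $C_1,C_2$, then $\lambda'=\lambda$.
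\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fact \ref{bert} we may assume that $\lambda-P$ is irreducible. A proper nonzero $\mathcal X$ gives, in suitable bases,
$$L(\lambda)=\begin{pmatrix}L_1&Z\\0&L_2\end{pmatrix}=\begin{pmatrix}1&0\\0&L_2\end{pmatrix}\begin{pmatrix}L_1&Z\\0&1\end{pmatrix}$$
with square diagonal blocks. By Fact \ref{cohn}, $L_1$ or $L_2$ is invertible. If $L_2$ is invertible, some nonzero scalar row $c$ equals $yL(\lambda)$ for a polynomial row $y$. Then $c\bv$ is a multiple of $\lambda-P$ by \eqref{null}. Its degree is less than $\deg P$, so $c\bv=0$, contrary to linear independence. If $L_1$ is invertible, use columns and the adjoint of \eqref{null}.

(2) The relation in (2) is an equivalence relation on $\C$ with constructible graph. So outside a finite union of classes, all classes have the same cardinality $k_0\leq\infty$. For every tuple $X$ of matrices, the spectrum of $P(X)$ is a union of classes.

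Let $k>\deg P$ be prime. Evaluating a leading monomial on the matrix units $e_{12},e_{23},\dots$ shows that $P$ is not central on $k\times k$ matrices. By Amitsur's theorem, generic $k\times k$ matrices generate a division algebra of degree $k$ \cite[Chapter 3]{Ro}. Since $k$ is prime, the characteristic polynomial of $P$ is irreducible over its center. Hence some $P(X)$ has $k$ distinct eigenvalues outside any prescribed finite set. So $k_0$ divides every large prime, and $k_0=1$.
\end{proof}

\subsection{The subordination matrices}
From now on $L$ is evaluated at $s_1,\dots,s_n$. For nonreal $\zeta$ we have $L(\zeta)^{-1}=\bv(\zeta-H)^{-1}\bv^*+(0\oplus L'^{-1})$. Put $G(\zeta)=(\id\otimes\tau)L(\zeta)^{-1}$ and $\eta(X)=\sum_{i\geq1}a_iXa_i$. The identity $\Theta_{\partial_i}=s_i$ gives
\begin{equation}\label{dyson}
G(\zeta)^{-1}+\eta(G(\zeta))=a_0(\zeta).
\end{equation}
Thus $G^{-1}$ is the matrix subordination function.

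By Fact \ref{alg} there is a finite set $\Sigma\subset\R$, containing $\Sigma_0\cap\R$, with the following properties. The function $G$ continues analytically from the upper half-plane across $\R\setminus\Sigma$. The law $\mu$ has a density $\rho$ that is smooth on $\R\setminus\Sigma$ and positive on $\supp\mu\setminus\Sigma$. Call the points of $\supp\mu\setminus\Sigma$ \emph{regular}. At a regular $\lambda$ put
$$G_+=G(\lambda+i0),\qquad G_-=G_+^*,\qquad\Gamma=\frac{G_--G_+}{2i},\qquad B_i^\pm=G_\pm a_i .$$
Then $\Gamma\geq0$ and $\Gamma_{11}=\pi\rho(\lambda)>0$. Both $G_+$ and $G_-$ solve \eqref{dyson}. It follows that
\begin{equation}\label{ward}
\frac{G_+^{-1}-G_-^{-1}}{2i}=\eta(\Gamma)=G_\pm^{-1}\Gamma G_\mp^{-1},\qquad\sum_iB_i^\pm\Gamma B_i^{\pm*}=\Gamma,
\end{equation}
\begin{equation}\label{recover}
G_\pm L(\lambda)=1+\sum_i(B_i^\pm)^2-\sum_iB_i^\pm x_i .
\end{equation}
By \eqref{recover} and Lemma \ref{stable}(1), neither tuple $B^\pm$ has a nontrivial invariant subspace. The range of $\Gamma$ is invariant by \eqref{ward}, so $\Gamma>0$.

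\begin{lemma}\label{fixed}
Let $\lambda,\lambda'$ be regular and let $\epsilon,\epsilon'$ be signs. Suppose that
$$X=\sum_iB_i^\epsilon(\lambda)XB_i^{\epsilon'}(\lambda')^*,\qquad X\neq0 .$$
Then $\lambda=\lambda'$, $\epsilon=\epsilon'$, and $X$ is a multiple of $\Gamma(\lambda)$.
\end{lemma}

\begin{proof}
Denote the tuples by $B,B'$. Conjugating by $\Gamma^{1/2}$ and $\Gamma'^{1/2}$, we may assume that $\sum B_iB_i^*=\sum B_i'B_i'^*=1$ and $\|X\|=1$. If $\|X^*y\|=\|y\|$, then equality holds throughout
$$\|X^*y\|^2=\Big\|\sum B_i'X^*B_i^*y\Big\|^2\leq\sum\|X^*B_i^*y\|^2\leq\|y\|^2 .$$
So the subspace of such $y$ is invariant under the $B_i^*$, and $X^*B_i^*y=B_i'^*X^*y$ on it. This subspace is therefore $\C^N$.

In the original coordinates, $Y=X\Gamma'^{-1}$ is invertible and $B_iY=YB_i'$. By \eqref{recover}, $L(\lambda)Y=Y'L(\lambda')$ for an invertible scalar matrix $Y'$. Lemma \ref{stable}(2) gives $\lambda=\lambda'$.

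Let $c$ be an eigenvalue of $Y$. Then $L(\lambda)(Y-c)=(Y'-c)L(\lambda)$. Since $L(\lambda)$ is invertible at some tuple of matrices, $Y-c$ and $Y'-c$ have the same rank. The coefficients of $L(\lambda)$ map $\ker(Y-c)$ into $\ker(Y'-c)$, so $Y=c$ by Lemma \ref{stable}(1). Hence $B=B'$ and $X=c\Gamma$. If the signs were different, we would get $\Gamma a_1=0$, which is impossible.
\end{proof}

\section{The main technical results}

Let $U\supset\Sigma$ be a nonempty finite union of bounded open intervals. Choose a real $\chi_0\in C_c^\infty(U)$ that is positive on $\Sigma$, and put
$$q=1_U(H),\qquad\bH=H\otimes1-1\otimes H,\qquad E=\chi_0(H)\otimes\chi_0(H).$$

\begin{theorem}\label{gap}
The element $\Omega=\partial_1H(\partial_1H)^*+\bH^2+E^2$ is invertible in $\fM$.
\end{theorem}

\subsection{Proof of Theorem \ref{gap}}
Let $\cT=C^*(\ell_1,\dots,\ell_n)$. Consider a representation of $\cT$ and a bounded self-adjoint operator $\Lambda$ in its commutant. For a compact set $J$ of regular points, let $\mathcal E(J)$ be the space of vectors $y$ in the spectral subspace of $\Lambda$ for $J$ that satisfy $Hy=\Lambda y$. Matrix functions of $\lambda$ will be evaluated at $\Lambda$ on this spectral subspace.

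\begin{lemma}\label{split}
If $y\in\mathcal E(J)$, then $\bv y=\bx_++\bx_-$, where $\bx_\pm$ lie in the same spectral subspace and
$$\bx_\pm=\sum_iB_i^\pm(\Lambda)\ell_i\bx_\pm .$$
\end{lemma}

\begin{proof}
Put $\bC=\sum a_i\ell_i$, so that $\bC^*X\bC=\eta(X)$. By \eqref{dyson},
$$L(\Lambda)=(1-\bC^*G_\pm)(G_\pm^{-1}-\bC).$$
By \eqref{null}, this operator annihilates $\bx=\bv y$. The matrix $K=\eta(\Gamma)$ is invertible by \eqref{ward}. Set
$$\bx_\mp=\pm(2iK)^{-1}(G_\pm^{-1}-\bC)\bx .$$
Then $\bx_++\bx_-=\bx$ and $K\bx_\mp=\bC^*G_\pm K\bx_\mp=\bC^*\Gamma G_\mp^{-1}\bx_\mp$. Expanding the square and using \eqref{ward}, we obtain
$$\big\|\Gamma^{1/2}(G_\mp^{-1}-\bC)\bx_\mp\big\|^2=(1-2+1)\langle K\bx_\mp,\bx_\mp\rangle=0 .$$
Since $\Gamma>0$, this proves the lemma.
\end{proof}

The next lemma is where the linear equation in \eqref{two} enters.

\begin{lemma}\label{corr}
\begin{enumerate}
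\item Let $y\in\mathcal E(J)$ and $y'\in\mathcal E(J')$ with $J\cap J'=\emptyset$. Then $\langle Zv_ay,v_by'\rangle=0$ for all $a,b$ and every $Z$ commuting with $\cT$.
\item If $\lambda$ is regular, $Hy=\lambda y$ and $Hy'=\lambda y'$, then $\langle v_ay,v_by'\rangle=\langle y,y'\rangle\Gamma_{ab}/\Gamma_{11}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix signs $\epsilon,\epsilon'$. For an $N\times N$ matrix $\mathbf Z$ over the commutant of $\cT$, put $\psi(\mathbf Z)=\langle\mathbf Z\bx_\epsilon,\bx'_{\epsilon'}\rangle$. Lemma \ref{split} and $\ell_i^*\ell_j=\delta_{ij}$ give
\begin{equation}\label{closed}
\psi\Big(\mathbf Z-\sum_iB_i^{\epsilon'}(\Lambda)^*\mathbf ZB_i^\epsilon(\Lambda)\Big)=0 .
\end{equation}
By Lemma \ref{fixed} and transposition, the map
$$X\mapsto X-\sum_iB_i^{\epsilon'}(\lambda')^*XB_i^\epsilon(\lambda)=X-\eta\big(G_{\epsilon'}(\lambda')^*XG_\epsilon(\lambda)\big)$$
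is invertible for $(\lambda,\lambda')\in J\times J'$. Its inverse is smooth near $J\times J'$. So on $J\times J'$ the inverse is an absolutely convergent sum of constant maps multiplied by functions $f(\lambda')g(\lambda)$. Apply this sum to $1_{J'}(\Lambda)\mathbf Z1_J(\Lambda)$, with $f(\Lambda)$ acting on the left and $g(\Lambda)$ on the right. This writes $1_{J'}(\Lambda)\mathbf Z1_J(\Lambda)$ in the form occurring in \eqref{closed}. Hence $\psi=0$. Now sum over the signs.

(2) Take $\Lambda=\lambda$. The matrix of inner products between the entries of $\bx_\epsilon$ and $\bx'_{\epsilon'}$ solves the equation of Lemma \ref{fixed}. It is therefore a multiple of $\Gamma$. So is the sum over the signs, and its $(1,1)$ entry is $\langle y,y'\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
The element $\Omega$ lies in the minimal tensor product $C^*(s)\otimes C^*(s)^{op}$, which is a subalgebra of $\cT\otimes_{\min}\cT^{op}$. If $\Omega$ is not invertible, some state of the larger algebra vanishes on it. Its GNS vector $y$ satisfies $\bH y=Ey=(\partial_1H)^*y=0$. Let $\cT$ act through the first leg and put $\Lambda=1\otimes H$. Then $y\in\mathcal E(J)$ for the compact set of regular points $J=\supp\mu\cap\{\chi_0=0\}$. By \eqref{dP},
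$$(\partial_1H)^*=\sum_av_aZ_a,\qquad Z_a=\sum_b\overline{(a_1)_{ab}}\,(1\otimes v_b^*),$$
and the $Z_a$ commute with $\cT$.

Cut $J$ into finitely many short pieces at points that are not atoms of the spectral measure of $y$. Let $y=\sum y_j$ be the corresponding decomposition. By Lemma \ref{corr}(1) and approximation, the vectors $(\partial_1H)^*y_j$ are mutually orthogonal. Their sum is zero, so each of them is zero. Thus there are null states of $\Omega$ that are concentrated on arbitrarily short intervals. Passing to a weak$^*$ limit, we may assume that $(H\otimes1)y=(1\otimes H)y=\lambda y$ with $\lambda\in J$.

Each $Z_ay$ is now a $\lambda$-eigenvector of $H\otimes1$ or zero. By Lemma \ref{corr}(2) and $\Gamma>0$, the relation $\sum v_aZ_ay=0$ forces $Z_ay=0$ for all $a$. The map $F\mapsto1\otimes F^*$ is a representation of $\cT$ on the conjugate Hilbert space. So the same lemma shows that the vectors $(1\otimes v_b^*)y$ are linearly independent. Hence $a_1=0$, a contradiction.
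\end{proof}

\subsection{A formula for the divergence}
Since $\Omega^{-1}\in\cS$, there are $T_1,T_2,T_3\in\cS$ such that
\begin{equation}\label{bez}
\partial_1H\,T_1+\bH T_2+ET_3=1 .
\end{equation}
The smooth derivation $\nu=\partial_1T_1+\iota T_2$ satisfies $\nu(H)=1-ET_3$. We identify a kernel $\kappa(x,y)$ with $\kappa(H\otimes1,1\otimes H)$. It acts on $L^2(M)$ by $\#$, through left and right multiplication by $H$. Put $\kappa^\flat(x,y)=\kappa(y,x)$.

\begin{proposition}\label{kernel}
If $\kappa$ is smooth and has compact support in $(\R\setminus\supp\chi_0)^2$, then
$$\Theta_{\nu\kappa}=\kappa^\flat\#\Theta_\nu-m_\kappa(H),\qquad
m_\kappa(x)=\int\frac{2\kappa(x,x)-\kappa(t,x)-\kappa(x,t)}{x-t}\,d\mu(t).$$
\end{proposition}

\begin{proof}
If $g$ vanishes near $\supp\chi_0$, then $g^{[1]}E=0$ and so $\nu(g(H))=g^{[1]}$. For $\kappa=g_1\otimes g_2$ with such $g_1,g_2$, the formula is \eqref{prod}. The general case follows by expanding $\kappa$ in a Fourier series and multiplying by cutoffs.
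\end{proof}

\begin{corollary}\label{cut}
For every $\eps>0$ there are smooth kernels $\kappa,f,r$ such that
$$1=\kappa+\bH f+r,\qquad r=(q\otimes q)r,\qquad\|\kappa\|_2<\eps,\qquad\|\Theta_{\nu\kappa}\|_2<\eps .$$
\end{corollary}

\begin{proof}
Take $\chi\in C_c^\infty(\R\setminus\supp\chi_0)$ equal to $1$ near $\supp\mu\setminus U$. Take an even $\psi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. With $\psi_\delta=\psi((x-y)/\delta)$, put
$$\kappa_\delta=\psi_\delta\,\chi(x)\chi(y),\qquad f_\delta=\frac{1-\psi_\delta}{x-y},\qquad r_\delta=\psi_\delta-\kappa_\delta .$$
The first two requirements hold for small $\delta$, and $\|\kappa_\delta\|_2\to0$ because $\mu$ has no atoms. Moreover,
$$m_{\kappa_\delta}(x)=2\chi(x)\int\Big(\frac{\chi(x)-\chi(t)}{x-t}+\chi(t)\frac{1-\psi((x-t)/\delta)}{x-t}\Big)\rho(t)\,dt .$$
This is bounded uniformly in $\delta$, since $\chi\rho\in C_c^\infty(\R)$ and the last fraction is odd in $x-t$. So $\Theta_{\nu\kappa_\delta}$ is bounded in $L^2(M)$. It tends weakly to zero, because $(\tau\otimes\tau)(\nu(F)\kappa_\delta)\to0$ for $F\in\cP$. By Mazur's lemma, suitable convex combinations satisfy all four requirements.
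\end{proof}

\section{Main problem: the free complementation theorem}

Keep $U$ and $q$ as above and put $A_U=A(1-q)\oplus\C q$. We first find a free complement of $A_U$, and then let $U$ shrink.

Call a derivation $D$ \emph{tangent} if $DH=q(DH)q$. This property passes to the real part. If $g\in C^1(\R)$ vanishes on $U$, then $g^{[1]}$ vanishes on $U\times U$, so $Dg(H)=0$. Hence the flow of the real part of a tangent admissible derivation fixes $A_U$ pointwise. Let $\mathcal G$ be the group of automorphisms of $M*R$ that fix $A_U$ pointwise. An automorphism of $M*W^*(z_j:j\in I)$ is always extended by the identity on the remaining $z_j$.

\subsection{Two families of automorphisms}
Put $Q=M*W^*(z_1,\dots,z_n)$. Let $\gamma:M\to Q$ be the embedding with $\gamma(s_j)=z_j$.

\begin{lemma}\label{swap}
For every finite $F\subset M$ and $\eps>0$ there are an automorphism $\beta$ of $Q$ belonging to $\mathcal G$ and a unitary $w\in Q$ such that $\|\beta(y)-w\gamma(y)w^*\|_2<\eps$ for $y\in F$.
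\end{lemma}

\begin{proof}
Both maps are trace-preserving homomorphisms, so it suffices to treat $F=\{s_1,\dots,s_n\}$. The derivation $D_0=\sum_jD_{\partial_j,z_j}$ sends $s_j$ to $z_j$ and $z_j$ to $-s_j$. Its flow $\gamma_t$ is a rotation, and $\gamma_{\pi/2}$ extends $\gamma$. Take $\kappa,f,r$ from Corollary \ref{cut} and consider
$$D_0-\sum_j\big[\,\cdot\,,(f\,\partial_jH)\#z_j\big]-\sum_jD_{\nu\kappa\partial_jH,\,z_j}.$$
It sends $H$ to $\sum_j\big((r+ET_3\kappa)\partial_jH\big)\#z_j$, so it is tangent. Its real part has the form $D=D_0+i[k,\cdot\,]+D_1$ with $k=k^*$ smooth. Apply \eqref{prod} to the derivation $\nu\kappa$ and the polynomial tensors $\partial_jH$. It shows that $D_1$ has $L^2$-norm at most $C(\|\kappa\|_2+\|\Theta_{\nu\kappa}\|_2)$ on each generator of $Q$.

Let $\beta_t$ be the flow of $D$, and let the unitaries $w_t$ solve $\dot w_t=i\beta_t(k)w_t$, $w_0=1$. For $y$ in the linear span of the generators,
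$$\frac{d}{dt}\,w_t^*\beta_t(\gamma_{-t}y)w_t=w_t^*\beta_t(D_1\gamma_{-t}y)w_t .$$
The right side is as small as we wish, uniformly in $t$. Take $y=z_j$ and integrate up to $t=\pi/2$.
\end{proof}

The unitary $w$ is not under control. The next lemma will be used to remove it.

\begin{lemma}\label{block}
For every $\eps>0$ there are a partition of unity $p_0=q,p_1,\dots,p_m$ in $A_U$, Haar unitaries $V_j$ generating $W^*(p_jz_0p_j)$ in the corners, and an automorphism $\sigma$ of $M*W^*(z_0)$ belonging to $\mathcal G$, such that $V=\sum_jV_j$ satisfies $\|\sigma(s_i)-Vs_iV^*\|_2<\eps$ for all $i$.
\end{lemma}

\begin{proof}
If $S$ is standard semicircular, the law of $e^{iTS}$ tends to Haar measure as $T\to\infty$. Matching the preimages of short arcs, we can fix $T$ so that $e^{iTS}$ is within $\eps/16$ in $L^2$ of a Haar unitary that generates $W^*(S)$.

Up to a null set, divide $\supp\mu\setminus U$ into intervals $I_1,\dots,I_m$ with lengths between $\delta/2$ and $\delta$. Put $p_j=1_{I_j}(H)$. Then $\tau_j=\tau(p_j)\geq c\delta$, with $c>0$ independent of $\delta$. Choose smooth $0\leq\chi_j\leq1$ supported in the interior of $I_j$, and set
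$$\xi=\sum_{j\geq1}\tau_j^{-1/2}\chi_j\otimes\chi_j,\qquad k=\xi\#z_0,\qquad d=-i\,\iota\xi+i\,\nu\bH\xi .$$
Since $d(H)=-iET_3\bH\xi$, the derivation $D_{d,z_0}$ is tangent. Let $D$ be its real part and $\beta_t$ its flow. We have $\|\bH\xi\|_2\leq\delta$, so $\|Ds_i-i[k,s_i]\|_2\leq C\delta$.

The symmetry of $\xi$ gives $\Theta_{\iota\xi}=0$. The kernel $\bH\xi$ is antisymmetric, so Proposition \ref{kernel} gives $\Theta_d=-i(\bH\xi)\#\Theta_\nu$. The elements $\chi_j(H)$ are fixed by the flow, so $Dk=\xi\#Dz_0$. The kernel $\bH\xi^2$ is bounded by $1/c$ and is supported where $0<|x-y|\leq\delta$. Therefore
$$\|Dk\|_2\leq c^{-1}\big\|1_{\{0<|x-y|\leq\delta\}}\#\Theta_\nu\big\|_2\longrightarrow0\qquad(\delta\to0),$$
uniformly in the choice of the $\chi_j$. Differentiating $e^{-itk}\beta_t(s_i)e^{itk}$ yields
$$\|\beta_T(s_i)-e^{iTk}s_ie^{-iTk}\|_2\leq CT\delta+2T^2\|Dk\|_2 .$$
Fix $\delta$ so that the right side is less than $\eps/4$.

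As $\chi_j\to1_{I_j}$, the element $k$ tends in $L^2$ to $\sum_{j\geq1}\tau_j^{-1/2}p_jz_0p_j$. Each summand is standard semicircular in its corner. We may therefore arrange that $e^{iTk}$ is within $\eps/8$ of $q+\sum_{j\geq1}V_j$. Choose any Haar generator $V_0$ of $W^*(qz_0q)$ and put $\sigma=\Ad(V_0+1-q)\circ\beta_T$.
\end{proof}

\subsection{A complement in the enlarged algebra}
\begin{proposition}\label{stab}
The algebra $A_U$ has a free complement in $M*R$ that is isomorphic to $R$.
\end{proposition}

\begin{proof}
We claim that for every $\eps>0$ there is $\theta\in\mathcal G$, acting only on $M*W^*(z_0,\dots,z_n)$, such that each $\theta(s_i)$ is within $2\eps$ of $W^*(A_U,z_0,\dots,z_n)$.

Take $p_j,V,\sigma$ from Lemma \ref{block} and let $\mathcal B=\operatorname{span}(p_j)$. In the factor $W^*(\mathcal B,z_1,\dots,z_n)$ choose a unitary $w_1$ with $w_1\gamma(p_j)w_1^*=p_j$. Apply Lemma \ref{swap} to the $s_i$ and the $p_j$. Since $\beta(p_j)=p_j$, the unitary $ww_1^*$ almost commutes with the $p_j$. By polar decomposition in $\mathcal B'\cap Q$, it is close to a unitary $v\in\mathcal B'\cap Q$. With sufficient accuracy in Lemma \ref{swap} we obtain
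$$\|\beta(s_i)-vw_1z_iw_1^*v^*\|_2<\eps .$$

The diagonal and off-diagonal parts of $z_0$ relative to the $p_j$ are $\mathcal B$-valued semicircular variables with zero cross-covariance. Hence these two parts and $Q$ are free over $\mathcal B$ \cite{Sh99}. The diagonal part generates $W^*(\mathcal B,V)\cong\mathcal B\otimes L(\mathbb Z)$. Let $Q'$ be generated by $Q$ and the off-diagonal part. The joint law of $V$ and $Q'$ is determined by two rules. First, $V$ commutes with $\mathcal B$. Second,
$$\tau(y_0V^{\epsilon_1}y_1\cdots V^{\epsilon_k}y_k)=0\qquad(k\geq1,\ \epsilon_l=\pm1,\ y_l\in Q')$$
whenever $E_{\mathcal B}(y_l)=0$ at each change of sign. The unitary $Vv^*$ obeys the same rules. So there is an automorphism $\pi$ that fixes $Q'$ and sends $V$ to $Vv^*$. Since $\beta(V)=V$, the automorphism $\theta=\pi\beta\sigma$ satisfies
$$\|\theta(s_i)-Vw_1z_iw_1^*V^*\|_2<2\eps .$$
This proves the claim. It holds equally for any other $n+1$ of the variables $z_j$.

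Let $(y_k)$ be $L^2$-dense in $M*R$, with each term repeated infinitely often. We construct $\alpha_k\in\mathcal G$ and increasing integers $m_k$, starting from $\alpha_1=\id$ and $m_1=0$. Approximate $\alpha_k^{-1}(y_k)$ within $1/k$ by a polynomial in the $s_i$ and $z_0,\dots,z_m$, where $m\geq m_k$. Apply the claim with the next $n+1$ variables, and put $m_{k+1}=m+n+1$ and $\alpha_{k+1}=\alpha_k\theta^{-1}$. For small $\eps$, the element $y_k$ is then within $2/k$ of
$$W^*\big(A_U,\ \alpha_{k+1}(z_j):j\leq m_{k+1}\big).$$
Also $\alpha_{k+1}(z_j)=\alpha_k(z_j)$ for $j\leq m_k$. The eventual values of the $\alpha_k(z_j)$ form a free semicircular family, free from $A_U$. Together with $A_U$ they generate $M*R$.
\end{proof}

\subsection{Removing the additional variables}\label{sec:abs}
Let $z$ be one of the $z_j$, and let $V$ now denote a Haar unitary that generates $W^*(z)$.

\begin{lemma}\label{absorb}
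For every $\eps>0$ there is an automorphism $\theta$ of $M*W^*(z)$ belonging to $\mathcal G$ such that $\|\theta(s_j)-s_j\|_2<\eps$ for all $j$, and $V$ is within $\eps$ of $\theta(M)$.
\end{lemma}

\begin{proof}
\emph{A long word.} Put $t_0=1/\sqrt2$ and
$$u=\frac{s_1-it_0}{s_1+it_0},\qquad b=\frac{(s_1+it_0)\otimes(s_1-it_0)}{2it_0}.$$
Then $\tau(u)=1-t_0(\sqrt{t_0^2+4}-t_0)=0$, the element $b$ is invertible, and $\partial_1u\cdot b=1\otimes u$. Let $g$ be a Haar unitary of the form $e^{iF(s_2)}$ with $F$ real and continuous. For $m\geq1$ set
$$w_i=ug^{(2m+1)^i},\qquad\pi_i=w_1\cdots w_i,\qquad w=\pi_m,\qquad\cD=\sum_{i=0}^{m-1}\pi_i\otimes\pi_i^{-1}.$$
The Leibniz rule gives $\partial_1w=(1\otimes w)\cD b^{-1}$. By Lemma \ref{words}, $\|\cD\|\leq4\sqrt m$, and the law of $\cD\cD^*/m$ tends to a law with no atom at zero. Given $\eps_1>0$, we can thus fix a real polynomial $f_0$ such that
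$$h=\tfrac im\cD^*f_0(\cD\cD^*/m)\quad\text{satisfies}\quad\|\cD h-i\|_2<\eps_1,\qquad\|h\|\leq C_0/\sqrt m$$
for all large $m$. Here and below $C_0$ depends only on $f_0$ and the fixed data.

\emph{Two estimates of the divergence.} We first show that
\begin{equation}\label{est1}
\|\Theta_{\partial_1bh}\|_2\leq C\|h\|_2 .
\end{equation}
Write $h=\sum h(y)\,y\otimes y^{-1}$, where $y$ runs over the group generated by the $w_i$. By Lemma \ref{words} these $y$ are orthonormal. Each equals $u^\epsilon y'$ with $\epsilon\in\{0,\pm1\}$, where $y'$ is $1$ or an alternating centered word beginning in $W^*(s_2)$. By \eqref{conc}, the term $y$ contributes $h(y)\,y'^{-1}X_\epsilon y'$, where $X_\epsilon\in W^*(s_1)$ is centered and depends only on $\epsilon$. For fixed $\epsilon$ these vectors are orthogonal. This proves \eqref{est1}.

Next, $g$ commutes with $\cN_1$ and $[\cN_1,u]$ is bounded. Expand $[\cN_1,\cD]$ by the Leibniz rule and group the terms by the differentiated factor $w_j\otimes w_j^{-1}$. Each group contains a partial sum of $\cD$, which has norm at most $4\sqrt m$. So $\|[\cN_1,\cD]\|\leq Cm^{3/2}$. Consequently, left and right multiplication by $h$ have commutators with $\cN_1$ of norm at most $C_0\sqrt m$. For fixed $b_1\in\cS$, inequality \eqref{crude} now gives
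\begin{equation}\label{est2}
\limsup_{m\to\infty}\|\Theta_{\partial_1b_1h}\|_2^2\leq\limsup_{m\to\infty}\|b_1h\|_2\|(\cN_1+1)b_1h\|_2\leq C_0\|b_1\|_2^2 .
\end{equation}
For fixed $m$, all these quantities are continuous in $g$ for the operator norm. We may therefore replace $F$ by a sufficiently close polynomial once $m$ is chosen. Then $h\in\cS$.

\emph{The flow.} Write $V=e^{iS}$ with $S$ uniformly distributed on $[-\pi,\pi]$. Fix a real centered polynomial $\varphi$ in $z$ with $\|e^{i\varphi}-V\|_2<\eps/2$. Take $\kappa,f,r$ from Corollary \ref{cut} and put
$$b_1=T_1\kappa\,\partial_1H\,b,\qquad b_2=(f+T_2\kappa)\,\partial_1H\,b,\qquad
D'=D_{\partial_1(b-b_1)h,\,\varphi}-\big[\,\cdot\,,(b_2h)\#\varphi\big].$$
By \eqref{bez}, $D'H=\big((r+ET_3\kappa)\partial_1H\,bh\big)\#\varphi$, so $D'$ is tangent. Also $\|b_1\|_2\leq C\|\kappa\|_2$, and
$$\|D'w-i\varphi w\|_2\leq\big(\eps_1+\|\cD\|\|b^{-1}\|\|b_1\|_2\|h\|+2\|b_2\|_2\|h\|\big)\|\varphi\|_2 .$$
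Choose, in this order, $\eps_1$ small, $f_0$, $\kappa$ with small $L^2$-norm, and $m$ large. By the last bound and \eqref{est1}, \eqref{est2}, the vectors
$$D's_j,\qquad D'z,\qquad D'w-i\varphi w$$
become arbitrarily small in $L^2$. The same holds for the real part $D$, since $D'(w^*)=-w^*(D'w)w^*$.

Let $\beta$ be the flow of $D$ at time one. Then $\|\beta(s_j)-s_j\|_2\leq\|Ds_j\|_2$. Differentiating $e^{-it\varphi}\beta_t(w)$ gives
$$\|\beta(w)-e^{i\varphi}w\|_2\leq\|Dw-i\varphi w\|_2+\|D\varphi\|_2 .$$
So we can arrange that $\|\beta(s_j)-s_j\|_2<\eps$ and $\|\beta(w)-Vw\|_2<\eps$. Let $\pi$ be the automorphism that fixes $M$ and sends $V$ to $Vw$. Then $\theta=\pi^{-1}\beta$ has the required properties, with $\|\theta(w)-V\|_2<\eps$.
\end{proof}

\begin{proposition}\label{iso}
There is an isomorphism $M\to M*R$ that fixes $A_U$ pointwise.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the $L^2$-closure of the set of tuples $(\theta(s_1),\dots,\theta(s_n))$ with $\theta\in\mathcal G$. It is a complete metric space. Each point defines an embedding of $M$ that fixes $A_U$. For $y\in M*R$ and $\eps>0$, the points whose image lies at distance less than $\eps$ from $y$ form an open set. We show that this set is dense.

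Translating by $\mathcal G$, it suffices to find such points near $(s_1,\dots,s_n)$. Approximate $y$ by a $*$-polynomial in the $s_j$ and in Haar generators $V_0,\dots,V_k$ of $W^*(z_0),\dots,W^*(z_k)$. Apply Lemma \ref{absorb} to these variables in turn, obtaining $\theta_0,\dots,\theta_k$. At step $l$, the unitary $V_l$ is close to a polynomial evaluated at $\theta_0\cdots\theta_l(s)$, because the earlier automorphisms fix $V_l$. Choose the later steps so small that this approximation persists. The resulting tuple is close to $s$, and its image comes within $\eps$ of $y$.

By Baire's theorem, some point of $\mathcal X$ gives a surjective embedding.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{stab} and \ref{iso}, every $A_U$ has a free complement in $M$ isomorphic to $R$. Since $\Sigma$ is finite and $\mu$ has no atoms, we can choose decreasing sets $U_k$ with $\sum_k\mu(U_k)^{1/2}<\infty$. Lemma \ref{patch} gives $M=A*N$ with $N\cong R$. The same conclusion for $P=x_1$ gives $M=W^*(s_1)*N'$ with $N'\cong R$. Both $A$ and $W^*(s_1)$ are separable, diffuse and abelian. The free product of isomorphisms $A\to W^*(s_1)$ and $N\to N'$ is the required automorphism.
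\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Bergman's theorem \cite{Be}, the centralizer of $P$ in $\cP$ is $\C[h]$ for some $h$. It is closed under the involution, so after an affine change we have $h=h^*$. If $h=f(h_1)$, then $h_1$ commutes with $P$ and lies in $\C[h]$, which forces $\deg f=1$. Thus Theorem \ref{main} applies to $h$, and $W^*(P(s))\subset W^*(h(s))$. A freely complemented diffuse abelian subalgebra is a masa \cite{Po83}. So each of the two properties in the corollary is equivalent to $W^*(P(s))=W^*(h(s))$.
\end{proof}

\section{Appendix}

\subsection{The prefix sums}
The following lemma is a version, for two generators, of the moment computation in \cite{OA}.

\begin{lemma}\label{words}
Use the notation of Lemma \ref{absorb}, with $g$ a Haar unitary.
\begin{enumerate}
\item The reduced words in $u,g$ that represent elements of $\langle w_1,\dots,w_m\rangle$ contain neither $u^2$ nor $u^{-2}$. Every nontrivial such word has trace zero.
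\item Every sum $\sum_{i\in I}\pi_i\otimes\pi_i^{-1}$ with $I\subset\{0,\dots,m-1\}$ has norm at most $4\sqrt m$.
\item The law of $\cD\cD^*/m$ converges to the free Poisson law with parameter $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The exponents $N_i=(2m+1)^i$ are odd, so the group lies in $\langle ug,g^2\rangle$. The Stallings graph of this subgroup has two vertices and just one $u$-edge, which joins them. This excludes $u^{\pm2}$. A nontrivial reduced word is therefore an alternating product of centered elements. In particular, $y\mapsto y\otimes y^{-1}$ has the trace of the regular representation.

(2) Let $i_0<\dots<i_k$ have gaps at least $2$. Each $c_l=\pi_{i_{l-1}}^{-1}\pi_{i_l}$ has the form $ug^{N_a}u\cdots ug^{N_b}$ with $a<b$, and different $c_l$ use disjoint sets of exponents. In a reduced product of the $c_l^{\pm1}$, cancellation affects only the initial $ug^{N_a}$ and the final $g^{N_b}$ of each factor. The second letter $u$ survives. So the $c_l$ are free generators. The sum over such a set of indices has norm at most $2\sqrt{k+1}$ \cite{AO}. Now split $I$ into its even and odd parts.

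(3) The $k$th moment of $\cD\cD^*$ counts the solutions of $\pi_{i_1}\pi_{j_1}^{-1}\cdots\pi_{i_k}\pi_{j_k}^{-1}=1$. For $m\geq k$, the total exponent of $g$, written in base $2m+1$, shows that $(j_1,\dots,j_k)$ is a permutation of $(i_1,\dots,i_k)$. Only $O(m^{k-1})$ such tuples contain two consecutive integers. By the proof of (2), any other such tuple is a solution exactly when it is one for free generators in place of the $\pi_i$. Thus the limiting moments are those for a normalized sum of free Haar unitaries, which converges to a circular variable.
\end{proof}

\subsection{Passing from corners to the whole algebra}
We use the following consequence of the free product calculus. Let $q$ be a nonzero projection in a tracial algebra $Q$. Put $\mathcal C=\C q+\C(1-q)$ and $B=B_0\oplus\C(1-q)$, where $B_0$ is separable and abelian with unit $q$. Then
\begin{equation}\label{trade}
(Q*_{\mathcal C}B)*R\cong Q*R\quad\text{by an isomorphism that fixes }Q .
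\end{equation}
Indeed, a unitary of the factor $Q*R$ conjugates $q$ to a projection $q'\in R$. Conjugating $B$ by it writes the left side as $Q*(R*_{\mathcal C'}B')$. The $q'$-corner of $R*_{\mathcal C'}B'$ is $q'Rq'*B_0\cong L(\F_\infty)$, and all amplifications of $L(\F_\infty)$ are isomorphic to it \cite{Dy,Ra}.

\begin{lemma}\label{patch}
Let $q_1\geq q_2\geq\cdots$ be projections in $A$ with $\sum_k\tau(q_k)^{1/2}<\infty$, and put $A_k=A(1-q_k)\oplus\C q_k$. If every $A_k$ has a free complement in $M$ isomorphic to $R$, then so does $A$.
\end{lemma}

\begin{proof}
We may assume that all $q_k$ are nonzero. Let $j_1,j_2:A_{k+1}\to M$ be embeddings that restrict to the inclusion of $A_k$. Suppose that $M=j_i(A_{k+1})*N_i$ with $N_i\cong R$ for $i=1,2$. We claim that for every finite set $F$ of contractions there is an automorphism $\theta$ of $M$ such that
\begin{equation}\label{near}
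\theta j_1=j_2,\qquad\|\theta(y)-y\|_2\leq9\tau(q_k)^{1/2}\quad(y\in F).
\end{equation}

Adjoin a third copy by setting $\widehat M=M*_{A_k}j_0(A_{k+1})$. This only adjoins an abelian algebra under $q_k$, as in \eqref{trade}. Fix $i\in\{1,2\}$ and $\eps>0$. Choose an algebra $B$, generated by $A_k$ and a finite partition of $q_k$ in $A_{k+1}$, and a splitting $N_i=N_i'*N_i''$ with $N_i''\cong R$, such that $F$ lies within $\eps$ of $j_i(B)*N_i'$. By \eqref{trade} there is an isomorphism $\iota_i:\widehat M\to M$ that fixes $j_i(A_{k+1})*N_i'$.

The algebra $M'=W^*(M,j_0(B))$ is a factor, since it has $N_i$ as a free component. Choose a unitary $v\in M'$ with $v-1\in q_kM'q_k$ and $\Ad v\circ j_i=j_0$ on $B$. Put $j'=\Ad v^*\circ j_0$ and $M''=W^*(j_i(B),N_i,j_0(B))$. Then
$$\widehat M=M'*_{j_i(B)}j'(A_{k+1})=M''*_{j_i(B)}j_i(A_{k+1})*_{j_i(B)}j'(A_{k+1}).$$
Let $\theta_i$ be the flip of the last two components, followed by $\Ad v$. Then $\theta_ij_i=j_0$. The flip fixes $M''$, so $\theta_i$ moves the elements of $F$ by at most $2\eps+4\tau(q_k)^{1/2}$. For small $\eps$, the automorphism $\theta=\iota_2\theta_2^{-1}\theta_1\iota_1^{-1}$ satisfies \eqref{near}.

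By \eqref{trade}, every $A_k$ also has a free complement isomorphic to $R$ in $A*R$. So there is an isomorphism $\alpha_1:M\to A*R$ that fixes $A_1$. Suppose that $\alpha_k$ fixes $A_k$. Apply the claim with $j_1$ the inclusion and $j_2=\alpha_k^{-1}|_{A_{k+1}}$. Let $F$ contain the first $k$ terms of a dense sequence of contractions in $M$, and the images under $\alpha_k^{-1}$ of the first $k$ terms of such a sequence in $A*R$. Then $\alpha_{k+1}=\alpha_k\theta$ fixes $A_{k+1}$. By \eqref{near}, both $\alpha_k$ and $\alpha_k^{-1}$ converge pointwise in $L^2$. The limits are mutually inverse isomorphisms, and they fix $A$.
\end{proof}

\end{document}
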